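\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\Ahat}{\widehat{A}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\MSpin}{M\mathrm{Spin}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}

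\title{Every Spin Bordism Class with Vanishing $\alpha$-Invariant Contains a Simply Connected Ricci-Positive Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for $n\ge2$ a class in $\Omega_n^{\Spin}$ contains a simply connected manifold of positive Ricci curvature if and only if it lies in the kernel of
\[
\alpha:\Omega_n^{\Spin}\longrightarrow KO_n.
\]
G.~H\"ohn and P.~H\"ohn had determined the rational span of the Ricci-positive classes. Our result holds integrally, includes all torsion classes, and gives connected representatives.

The representatives are singular $S^3$-fibrations over manifolds of positive Bakry--\'Emery Ricci curvature. They realize all sums of certain towers of projective bundles whose base is arbitrary but of small dimension. The theorems of Stolz and of Anderson, Brown and Peterson are then used to show that these towers, multiplied by three fixed manifolds, generate $\ker\alpha$.
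\end{abstract}

\section{Introduction}

Which Spin bordism classes contain a manifold of positive Ricci curvature? In 1991, G.~H\"ohn suggested that rationally the $\Ahat$-genus is the only obstruction \cite[p.~57, fn.~4]{HoehnDiplom}. Dessai confirmed this up to dimension $100$ \cite{Dessai}. Recently G.~H\"ohn and P.~H\"ohn proved it in all dimensions, using complete intersections of quadrics \cite{HH}.

Their theorem describes a rational span. It does not reach individual integral classes or torsion, and it allows disjoint unions. The last point matters, because connected sums of simply connected Ricci-positive manifolds are not known to be Ricci-positive. Reiser found connected Ricci-positive representatives for all classes of $\Omega_*^{SO}/\mathrm{Torsion}$, and recorded the corresponding problem for the kernel of $\Ahat$ in Spin bordism as open \cite{Reiser}.

\medskip
For positive scalar curvature the answer is known. Write $\Omega_*=\Omega_*^{\Spin}$, and let $\alpha:\Omega_*\to KO_*$ be the index of the Dirac operator. It vanishes on manifolds of positive scalar curvature \cite{Hitchin}, and Stolz proved that there is no other obstruction \cite{Stolz}. We show that positive Ricci curvature has the same answer. Throughout, simply connected manifolds are connected.

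\begin{theorem}\label{thm:main}
Let $n\ge2$. A class $x\in\Omega_n$ is represented by a closed simply connected Spin manifold with $\Ric>0$ if and only if $\alpha(x)=0$.
\end{theorem}

Tensoring with $\Q$ gives the theorem of \cite{HH}. The bordism argument of Gromov and Lawson \cite{GL} gives the following consequence.

\begin{corollary}
Every closed simply connected Spin manifold of dimension at least $5$ and positive scalar curvature is obtained from a simply connected Ricci-positive manifold by surgeries of codimension at least $3$.
\end{corollary}

The theorem concerns bordism classes, not diffeomorphism types. It does not address the H\"ohn--Stolz conjecture on the Witten genus \cite{StolzWitten}.

\medskip
The kernel of $\alpha$ consists of $\HP^2$-bundles \cite{Stolz,KS}. Shrinking the fibres gives positive scalar curvature over any base $Q$, but gives positive Ricci curvature only if $Q$ has it. Instead we embed $Q$, with codimension $5$, in a manifold $X$ of positive weighted Ricci curvature, and insert the $\HP^2$-bundle into an $S^3$-bundle over $X$. Near $Q$ the $3$-spheres contract while $Q$ expands, and the curvature of $Q$ becomes irrelevant. Section~2 carries this out for a large class of $Q$. Section~3 shows that this class suffices.

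Several ideas come from earlier work. Warping by a sphere to gain Ricci curvature goes back to Sha and Yang \cite{SY}, and its relation to weighted curvature is explained by Lott \cite{Lott}. Hupp, Naber and Wang used a contracting $S^2$-factor to blow up points of a $4$-manifold \cite{HNW}. Proposition~\ref{prop:insert} is a version of their construction along arbitrary submanifolds. Surgery for weighted metrics is studied in \cite{RT}. Our caps are variants of the cores of Perelman \cite{Perelman} and Burdick \cite{Burdick}, and Lemma~\ref{lem:core} is an equivariant substitute for the results on sphere bundles in \cite{Burdick2,Reiser}.

\section{Geometric background}

In this section $G$ denotes a compact Lie group. Second fundamental forms refer to the outward normal, and \emph{convex} means $\II>0$. A boundary with $\II\ge0$ becomes convex after a $C^2$-small conformal change that is trivial on the boundary. We use this without comment.

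If $P\to B$ is a principal $G$-bundle with connection and $F$ is a Riemannian $G$-manifold, then $g_B+g_F$ denotes the connection metric on $P\times_GF$. If $B$ and $F$ are compact and Ricci-positive, then $g_B+\eps^2g_F$ is Ricci-positive for small $\eps$ \cite[9.70]{Besse}.

\subsection{Caps}

\begin{proposition}[Perelman \cite{Perelman}; see also \cite{BWW}]\label{prop:glue}
Let two compact Ricci-positive manifolds be glued by an isometry of boundary components along which $\II_1+\II_2>0$. Then the union has a Ricci-positive metric that agrees with the given ones outside an arbitrarily small neighbourhood of the seam.
\end{proposition}

The proof interpolates in the normal coordinate only, so it preserves isometric group actions.

A \emph{$G$-cap} is a compact connected $G$-manifold with an invariant Ricci-positive metric and nonempty convex boundary. Two invariant Ricci-positive metrics are \emph{isotopic} if they are joined by a path of such metrics.

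\begin{lemma}\label{lem:caps}
\begin{enumerate}[label=\textup{(\alph*)}]
\item If the boundary metric of a $G$-cap is Ricci-positive, it can be replaced by any isotopic metric.
\item The disc bundle of a $G$-vector bundle of rank at least $2$ over a closed connected Ricci-positive $G$-manifold is a $G$-cap. Its boundary carries a connection metric with small fibres.
\item Let $Z$ be a sphere, or a complex or quaternionic projective space, of real dimension at least $4$. Let $G$ act isometrically and fix $o\in Z$. Then the complement of a ball about $o$ is a $G$-cap with round boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $k_s$, $s\in[0,1]$, be the isotopy, stationary near its ends, on a boundary of dimension $m$. Consider $dt^2+t\,k_{s(t)}$ with $s(t)=\eta\log(t/T)$. The shape operator of the slices is $(1+O(\eta))/2t$. Hence $\Ric(\partial_t,\partial_t)=(m/4+O(\eta))t^{-2}$. The tangential Ricci curvature is at least $\mathrm{const}/t-O(t^{-2})$, and the mixed terms are $O(\eta t^{-3/2})$. So $\Ric>0$ for small $\eta$ and large $T$. After scaling by $\sqrt T$, the cap has $\II\ge\mathrm{const}/\sqrt T>1/2T$. Attach the cylinder by Proposition~\ref{prop:glue} and rescale.

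(b) Take one half of the doubled disc bundle, with a connection metric with small round fibres. Its boundary is totally geodesic.

(c) This is clear for spheres. Otherwise the complement is a disc bundle over a hyperplane. By (b) it is a cap whose boundary is a Berger sphere with short fibres. Lengthening the fibres is an isotopy to the round metric, so (a) applies.
\end{proof}

The next lemma makes a bundle of caps Ricci-positive over any closed base.

\begin{lemma}\label{lem:plug}
Let $C$ be a $G$-cap, and let $v$ solve $\Delta v=-1$, $v|_{\partial C}=0$. Let $P\to B$ be a principal $G$-bundle with connection over a closed Riemannian manifold. On $P\times_GC$ put
\[
g_{\Lambda,\lambda}=(1+\lambda v)^2\Lambda^2g_B+g_C .
\]
If $\lambda>0$ is small and $\lambda\Lambda^2$ is large, then $\Ric\ge\lambda/2$. The second fundamental form of the boundary is the direct sum of that of $C$ and a horizontal term $O(\lambda)$.
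\end{lemma}

\begin{proof}
Use normal coordinates for $\Lambda^2g_B$ and the radial gauge at a point of $B$. Along the fibre over that point, the metric agrees up to $O(\Lambda^{-2})$ in $C^2$ with the warped product $(1+\lambda v)^2g_{\mathrm{flat}}+g_C$. The latter has Ricci tensor $\Ric_C+O(\lambda)$ on $C$, and $\lambda+O(\lambda^2)$ in the flat directions. The normal field of the boundary is vertical and $G$-invariant, which gives the last assertion.
\end{proof}

\subsection{Weighted metrics}

Fix an integer $q\ge2$. A \emph{$q$-weighted metric} on $X$ is a metric $g$ together with a function $u>0$ such that
\[
\Ric_u:=\Ric_g-q\,u^{-1}\Hess u>0 .
\]
On a linear $S^q$-bundle with connection over $X$ put
\[
g_\eps=g+\eps^2u^2g_{S^q}.
\]
Over a compact set, the Ricci tensor of $g_\eps$ is $\Ric_u+O(\eps^2)$ horizontally and $(q-1)(\eps u)^{-2}+O(1)$ vertically, with mixed terms $O(\eps)$. It is therefore positive for small $\eps$.

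Conversely, an $O(q+1)$-invariant Ricci-positive metric on $X\times S^q$ is a warped product and defines a $q$-weighted metric on $X$. In particular, Proposition~\ref{prop:glue} applies to weighted metrics.

Let $N=\dim X$, and let $B$ be a closed submanifold of the interior, of dimension $b$ and codimension $c\ge3$. Fix a metric connection on its normal bundle $\nu$. On $(0,t_0)\times S(\nu)$ we consider metrics and weights
\begin{equation}\label{eq:neck}
dt^2+f(t)^2g_{S^{c-1}}+h(t)^2g_B,\qquad h=\mathrm{const}\cdot t^{-\beta},\qquad u=u(t),
\end{equation}
with $f\le h$. Put
\[
p=tf'/f,\qquad \gamma=tu'/u,\qquad \Pi=(c-1)p-b\beta+q\gamma,
\]
and let a dot denote $-t\,d/dt$. The curvatures of $B$ and $\nu$ contribute $O(h^{-2})$ to the Ricci tensor. Up to an error $O(t^2/h^2)$, the tensor $t^2\Ric_u$ is thus diagonal, with entries
\begin{equation}\label{eq:R}
\begin{aligned}
R_t&=(c-1)(p-p^2+\dot p)-b(\beta+\beta^2)+q(\gamma-\gamma^2+\dot\gamma),\\
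R_S&=(c-2)\,t^2/f^2-p(\Pi-1)+\dot p,\\
R_B&=\beta(\Pi-1)
\end{aligned}
\end{equation}
on the radial, spherical and base directions. The error tends to $0$ with $t$.

\begin{lemma}\label{lem:neck}
Let $(g,u)$ be a $q$-weighted metric on $X$, and let $\beta>0$ be small. There is a $q$-weighted metric on $X\setminus B$, unchanged outside a prescribed neighbourhood of $B$, which near $B$ has the form \eqref{eq:neck} with constant exponents
\[
p=1+\delta,\qquad \gamma=\beta(N-2)/q,\qquad 0<\delta\le\beta,
\]
and with $R_t>0$ and $R_B>0$.
\end{lemma}

\begin{proof}
Put $\psi=-q\log u$, so that $\Ric_u=\Ric+\Hess\psi-d\psi^2/q$. Replace $(g,\psi)$ by $(e^{2\varphi}g,\psi+(N-2)\varphi)$. In the conformal transformation formulas the terms $\Hess\varphi$ cancel, and $\Ric_u$ becomes
\begin{equation}\label{eq:conf}
\Ric_u-(\Delta\varphi)g+O\bigl(|d\varphi|^2+|d\varphi||d\psi|\bigr).
\end{equation}
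Let $r$ be the distance to $B$. Take $\varphi=\sigma\varphi_0$, where $\sigma=\beta/(1+\beta)$ and $\varphi_0$ is supported near $B$ and equals $-\log r$ for $r\le r_0$. We have $\Delta\log r=(c-2)r^{-2}+O(r^{-1})$. So \eqref{eq:conf} is positive for $r\le r_0$ if $r_0$ and $\sigma$ are small. For $r\ge r_0$ it is positive once $\sigma$ is small enough.

We apply this change not to $(g,\psi)$ itself, but to
\[
g'=g_0+\chi(r)(g-g_0),\qquad \psi'=\chi(r)\psi .
\]
Here $g_0=dr^2+r^2g_{S^{c-1}}+g_B$ in exponential coordinates. The function $\chi$ vanishes near $0$, equals $1$ for $r\ge r_1$, and satisfies $r|\chi'|+r^2|\chi''|\le\eta$.

The smooth tensor $g-g_0$ vanishes along $B$. For $r\le r_1$ it follows that $\Ric_{g'}=O(r^{-1})$, that the estimate for $\Delta\log r$ persists, and that $r|d\psi'|+r^2|\Hess\psi'|=O(r_1+\eta)$. There $r^2$ times \eqref{eq:conf} is at least
\[
\sigma(c-2)-O(\sigma^2+r_1+\eta).
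\]
This is positive for $r_1,\eta\ll\sigma$.

Near $B$ the new metric is $r^{-2\sigma}g_0$. With $t=r^{1-\sigma}/(1-\sigma)$, it has the form \eqref{eq:neck} with $f=t/(1+\beta)$ and $\gamma=\beta(N-2)/q$. Thus $\Pi-1=(c-2)(1+\beta)$, and
\[
R_t=\beta(c-2)-O(\beta^2),\qquad R_S=R_B=(c-2)\beta(1+\beta).
\]
Finally, at very small $t$, let $p$ increase from $1$ to $1+\delta$ as $t$ decreases. Then $\dot p\ge0$ and $t/f\ge1+\beta$, so the entries \eqref{eq:R} stay positive for small $\delta$.
\end{proof}

\begin{proposition}[Insertion]\label{prop:insert}
Let $X$ be compact and $q$-weighted, and let $B$ be as above, with $\nu=P\times_G\R^c$ and tubular neighbourhood $U$. Suppose we are given:
\begin{itemize}
\item a $G$-equivariant linear $S^q$-bundle $L\to S^{c-1}$ with invariant connection, and its metrics $k_\rho=g_{S^{c-1}}+\rho^2g_{S^q}$;
\item a $G$-cap $C$ with $\partial C=L$, whose boundary metric is isotopic to $k_\rho$ for all small $\rho$;
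\item a linear $S^q$-bundle $S\to X\setminus B$ with connection, which over $U\setminus B$ is the radial pullback of $P\times_GL$.
\end{itemize}
Then, for all sufficiently small $\eps$, the manifold
\[
S|_{X\setminus U}\ \cup\ (P\times_GC)
\]
has a Ricci-positive metric that equals $g_\eps$ outside a prescribed neighbourhood of $B$. A compact group preserving all the data also preserves this metric.
\end{proposition}

\begin{proof}
Choose $\rho$ so small that $k_\tau$ has $\Ric\ge1/2$ for all $\tau\le\rho$. By Lemma~\ref{lem:caps}(a) we may assume that $\partial C$ carries $k_\rho$. Apply Lemma~\ref{lem:neck}, with a connection coming from $P$. Near $B$ we then have
\[
g_\eps=dt^2+h^2g_B+f^2k_{\eps u/f}.
\]
The slices are iterated Riemannian submersions with totally geodesic fibres, so the mixed Ricci terms involving $\partial_t$ vanish. Where $\eps u/f\le\rho$, the tensor $t^2\Ric$ equals $R_t$ radially, equals $R_B$ along $B$, and is at least $t^2/(2f^2)-O(1)$ along $L$. The error is $O(t^2/h^2)$, uniformly in $\eps$. Since $f/t\to0$ as $t\to0$, there is a $t_0$, independent of $\eps$, such that $\Ric>0$ wherever $t\le t_0$ and $\eps u/f\le\rho$. Over the compact complement of $\{t<t_0\}$ we have $\Ric>0$ for small $\eps$.

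The ratio $\eps u/f$ increases without bound as $t$ decreases. Cut the neck at the value $t=t_\eps$ where it equals $\rho$. As $\eps\to0$, the quantities $t_\eps$, $\theta:=f/t$ and $t/h$ at the cut all tend to $0$. The new boundary has $\II=\beta/t$ along $B$ and $\II\ge-2/t$ along $L$.

Give $P\times_GC$ the metric $f^2g_{\Lambda,\lambda}$ with $\Lambda=h/f$ and $\lambda=\theta^{3/2}$. Since $\lambda\Lambda^2\to\infty$, it is Ricci-positive by Lemma~\ref{lem:plug}. Its boundary is isometric to the cut. It has $\II=O(\theta^{1/2}/t)$ along $B$ and $\II\ge\mathrm{const}/(\theta t)$ along $L$. So Proposition~\ref{prop:glue} applies. All choices can be made invariantly.
\end{proof}

\begin{lemma}[Closing the boundary]\label{lem:close}
Let $X$ be $q$-weighted with compact convex boundary, and let $S\to X$ be a linear $S^q$-bundle with connection. For small $\eps$, the disc bundle of $S|_{\partial X}$ can be attached to $(S,g_\eps)$ with $\Ric>0$, without changing $g_\eps$ away from the boundary.
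\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:plug} over $(\partial X,u^{-2}g)$ to a convex spherical ball with unit boundary, taking $\Lambda=1/\eps$ and $\lambda=\eps^{3/2}$. The metric $\eps^2g_{\Lambda,\lambda}$ has $\Ric\ge\eps^{-1/2}/2$, and the pullback of $u|_{\partial X}$ has uniformly bounded gradient and Hessian. Hence $u^2\eps^2g_{\Lambda,\lambda}$ is Ricci-positive, and its boundary metric is that of $g_\eps$.

Its second fundamental form is at least $\mathrm{const}/\eps$ vertically and is $O(\eps^{1/2})$ horizontally. That of $g_\eps$ is bounded, and is uniformly positive horizontally. Apply Proposition~\ref{prop:glue}.
\end{proof}

\begin{proposition}[Removal]\label{prop:remove}
Let $X$ be compact and $3$-weighted, with convex or empty boundary. Let $B\subset X$ be a compact neat submanifold of codimension at least $3$. Then the complement of an open tubular neighbourhood of $B$, with corners rounded, is $3$-weighted with convex boundary.
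\end{proposition}

\begin{proof}
Choose $\kappa>0$ below all principal curvatures of $\partial X$, and choose $D$ with $\partial_n\log u>-D$ on $\partial X$. On $[-s_0,0]\times\partial X$ take the metric and weight
\[
ds^2+\Bigl(\frac{\cos\mu s}{\cos\mu s_0}\Bigr)^2g|_{\partial X},\qquad e^{-D(s+s_0)}\,u|_{\partial X},
\]
where $\mu\tan\mu s_0=\kappa$. Here $\Ric_u\ge\mu^2-O(1)$ as $\mu\to\infty$, and Proposition~\ref{prop:glue} attaches this collar to $X$. We may therefore assume that $g$ extends smoothly to the double of $X$, and that $B$ is a product near the boundary.

Carry out the proof of Lemma~\ref{lem:neck} along the double of $B$, with reflection-invariant choices. The weight need not extend to the double, because the estimates are pointwise and are needed only on $X$. The old boundary remains totally geodesic.

Now change the exponents at very small $t$, in the direction of decreasing $t$. First raise $\gamma$ monotonically to $1/2$. This increases $R_t$ and $R_B$. Then lower $p$ from $1+\delta$ to $-\beta$, with $|\dot p|$ small. During this second step
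\[
R_t\ge\tfrac34-O(\beta+|\dot p|),\qquad \Pi-1\ge\tfrac12-(N-1)\beta .
\]
Both steps take place in an interval of bounded length in $\log t$. If we start where $f/t$ is small enough, $R_S$ stays positive too. At the end $f$ and $h$ are both proportional to $t^{-\beta}$, so cutting there produces a convex face.

This face meets the old boundary orthogonally. Make the old boundary convex by a small conformal change. The two faces then have strictly convex defining functions, and a regularized maximum of these rounds the corner convexly.
\end{proof}

\subsection{Projective spaces with prescribed normal bundle}

\begin{lemma}\label{lem:core}
Let $Z$ be $S^4$, $S^8$, or a complex or quaternionic projective space of positive dimension. Let $G$ act isometrically and fix $o\in Z$, and let $\nu\to Z$ be a $G$-vector bundle of rank $k\ge3$. Then there are a closed simply connected $G$-manifold $Y\supset D(\nu)$, a $G$-map $\pi:Y\to Z$ extending the bundle projection, and a fixed point $y\notin D(\nu)$ such that:
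\begin{enumerate}[label=\textup{(\roman*)}]
\item $\pi(y)=o$, $T_yY\cong T_oZ\oplus\nu_o$, and $w_2(Y)=\pi^*w_2(TZ\oplus\nu)$;
\item the complement of a ball about $y$ is a $G$-cap with round boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m,q\ge2$, give the sphere $S(\R^m\oplus\R\oplus\R^{q+1})$ the metric
\[
dt^2+\cos^2t\;g_{S^m}+R(t)^2g_{S^q},\qquad 0\le t\le\pi/2,
\]
where $R$ is a strictly concave smoothing of $\min(\sin t,\eps\sqrt{\sin t})$. This metric has positive sectional curvature. The equator $S(\R^m\oplus\R^{q+1})$ is totally geodesic, and linear interpolation between $R$ and $\sin t$ is an isotopy of its metric to the round one.

Away from $t=0$, the metric is $g_\eps$ over the round hemisphere $S^{m+1}_+$ with the concave weight $\sqrt{\sin t}$. The $O(m)$-fixed points of this hemisphere on the positive side of the equator form an arc. We apply Proposition~\ref{prop:insert} at interior points of this arc. The negative half of the sphere remains a ball about $y=(0,-1,0)$, and its complement satisfies (ii) by Lemma~\ref{lem:caps}(a).

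\emph{Case $\dim Z\ge4$.} Take $\R^m=\nu_o$ and $\R^{q+1}=T_oZ$. Let $Z_0\subset Z$ be the cap of Lemma~\ref{lem:caps}(c). Give $C=S(\nu\oplus\R)|_{Z_0}$ a connection metric with small fibres, trivial near the boundary. It is a $G$-cap bounded by $S(\nu_o\oplus\R)\times S(T_oZ)$. Insert $C$ at one point of the arc. The part of the sphere that remains is $S(\nu_o\oplus\R)\times D(T_oZ)$. Hence $Y=S(\nu\oplus\R)$ and $y=(o,-1)$, and (i) holds.

\emph{Case $Z=\CP^1=S(T_oZ\oplus\R)$.} Take $\R^m=T_oZ$ and $\R^{q+1}=\nu_o$. Choose two points $p_\pm$ on the arc. There is a $G$-map $\pi:S^3_+\setminus\{p_\pm\}\to Z$ which is radial projection near $p_+$, is reflected radial projection near $p_-$, and equals $o$ outside a small neighbourhood of the segment between them. It is a deformation of the normalized map $(x,s)\mapsto(x,s^2-1)$.

Replace the trivial $S^q$-bundle by $\pi^*S(\nu)$. At both points insert $D(\nu)$, which is a cap by Lemma~\ref{lem:caps}(b). Then $Y$ is the boundary of the disc bundle of $\pi^*\nu$ over a $3$-ball with two holes. So $Y$ is simply connected and (i) holds.
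\end{proof}

\subsection{Towers of projective bundles}

A \emph{tower} over a closed manifold $B_0$ starts from a principal bundle $P_0\to B_0$ with compact structure group $K_0$. At stage $j$, the group $K_{j-1}$ acts on a complex or quaternionic vector space $V_j$ by semilinear isometries and fixes a unit vector. With $U_j$ the group of unit scalars, put
\[
K_j=U_j\rtimes K_{j-1},\qquad P_j=P_{j-1}\times S(V_j),\qquad
B_j=P_j/K_j=P_{j-1}\times_{K_{j-1}}\mathbb P(V_j).
\]
The fixed vector gives a section of $B_j\to B_{j-1}$.

Let $\Gamma=Sp(1)^3/\{\pm1\}\subset PSp(3)$, and let $\HH_{ij}$ be $\HH$ with the action $x\mapsto a_ixa_j^{-1}$. The action on $\HH_{13}\oplus\HH_{23}\oplus\HH_{33}$ is semilinear, fixes $(0,0,1)$, and induces the standard action on $\HP^2$. An \emph{$\HP^2$-tower} is a tower $E\to Q\to\dots\to B_0$ whose last stage is given by a homomorphism to $\Gamma$ and this action.

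\begin{lemma}\label{lem:A}
There are closed Spin manifolds $A_1$, $A_4$, $A_8$ with $\dim A_a=a$ such that $\alpha(A_a)$ generates $KO_a$. The manifold $A_a\times D^5$ embeds, as a Spin manifold, in $D^6$ if $a=1$, and in a linear $D^5$-bundle $D(\eta_a)\to S^a$ if $a=4,8$. The stable tangent bundle of $A_a$ is pulled back from an even multiple of a class in $\widetilde{KO}(S^a)$.
\end{lemma}

\begin{proof}
Let $A_1$ be a circle in $D^6$ with the twisted framing. The groups $\pi_3SO(5)$ and $\pi_7SO(5)$ are infinite cyclic, and their images in the stable groups have index $1$ and $8$. The $J$-homomorphism maps them to $\pi_8S^5=\Z/24$ and $\pi_{12}S^5=\Z/30$ \cite{Toda}.

Let $\eta_4$ and $\eta_8$ be $24$ and $30$ times a generator. Stably they are $24$ and $240$ times a generator. As $J(\eta_a)=0$, there is a map $(D(\eta_a),S(\eta_a))\to(S^5,*)$ of degree one on each fibre. Let $A_a$ be the preimage of a regular value. It maps to $S^a$ with degree one, and its stable tangent bundle is the pullback of $\eta_a$. Hence $p_1[A_4]=\pm48$ and $p_2[A_8]=\pm1440$, so $\Ahat(A_4)=\mp2$ and $\Ahat(A_8)=\mp1$.
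\end{proof}

We call a Spin manifold $A\times E$ \emph{admissible} if $A$ is a possibly empty product of copies of $A_1$, $A_4$, $A_8$, and $E$ is a Spin $\HP^2$-tower over a closed manifold $B$ such that
\begin{equation}\label{eq:adm}
d\ge2b+8,\qquad\text{where } b=\dim B,\quad d=\dim E-b .
\end{equation}
The base $B$ is otherwise arbitrary, and need not be orientable. Products and negatives of admissible manifolds are admissible. Let $I\subset\Omega_*$ be the subgroup generated by their classes.

\begin{theorem}\label{thm:geom}
Every nonzero class in $I_n$ is represented by a simply connected Spin manifold with $\Ric>0$.
\end{theorem}

To prove this, put $\xi=\HH_{13}$ and $\nu_5=\HH_{12}\oplus\R$. We use the same letters for the associated bundles. A \emph{$\Gamma$-structure} on a manifold $U$ is a principal $\Gamma$-bundle together with a Spin structure on $TU\oplus\xi$.

Call a compact manifold with $\Gamma$-structure \emph{embeddable} if it embeds, with codimension $0$ and preserving the structure, in the interior of some $X$ of the following kind: $X$ is compact and simply connected, has a $\Gamma$-structure, and is $3$-weighted with convex or empty boundary.

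\begin{lemma}\label{lem:step}
Let $Z$ and $\nu$ be as in Lemma~\ref{lem:core}, and let $P\to B$ be a principal $G$-bundle over a closed manifold. Give $U'=P\times_GD(\nu)$ a $\Gamma$-structure whose $\Gamma$-bundle comes from a $G$-equivariant bundle on $Z$. Then
\[
U=P\times_GD(T_oZ\oplus\nu_o)
\]
has a $\Gamma$-structure, with $\Gamma$-bundle restricted from the section $o$, such that $U'\sqcup V$ is embeddable whenever $U\sqcup V$ is. The passage from $U'$ to $U$ commutes with products with Spin manifolds.
\end{lemma}

\begin{proof}
Put $\widehat Y=P\times_GY\supset U'$, and extend the $\Gamma$-bundle by means of $\pi$. Both $Y$ and $Z$ are simply connected. By the Serre spectral sequence, $H^1(\widehat Y,U';\F_2)=0$, and $H^2(\widehat Y,U';\F_2)$ injects into $H^2(Y;\F_2)$. On a fibre, $w_2(TY\oplus\xi)=\pi^*w_2(TZ\oplus\nu\oplus\xi)=0$. So the $\Gamma$-structure extends uniquely to $\widehat Y$.

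Identify $U$ with a tubular neighbourhood of the section $y$, and give it the opposite of the induced structure. If $U\sqcup V\subset X$, replace $U$ by $\widehat Y\setminus\operatorname{int}U$. The result $X'$ is simply connected, has a $\Gamma$-structure, and contains $U'\sqcup V$.

Apply Proposition~\ref{prop:insert} to the trivial $S^3$-bundle and the cap $(Y\setminus\text{ball})\times S^3$. This gives an $O(4)$-invariant Ricci-positive metric on $X'\times S^3$, hence a $3$-weighted metric on $X'$ that is unchanged near the boundary. The last assertion follows from the uniqueness of the extension.
\end{proof}

\begin{proposition}\label{prop:embed}
Let $A^{(i)}\times E_i$ be finitely many admissible $n$-manifolds, with last stages $E_i\to Q_i$. Give each $D(\nu_5)\to Q_i$ a $\Gamma$-structure with the $\Gamma$-bundle of the tower. Then the disjoint union of the manifolds $A^{(i)}\times D(\nu_5)$ is embeddable.
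\end{proposition}

\begin{proof}
We treat one summand $A\times E$ at a time, and apply Lemma~\ref{lem:step} to the stages of $Q$ from the top down. At stage $j$, both the vector bundle and the $\Gamma$-bundle are associated with $P_j$. They therefore come from $K_{j-1}$-equivariant bundles on $\mathbb P(V_j)$, and the lemma returns bundles associated with $P_{j-1}$. We arrive at $A\times D(\nu)$, where $\nu\to B$ has rank $d-3\ge b+5$.

Thus $\nu=\R^5\oplus\nu''$. Write $A=A'\times A_a$. By Lemma~\ref{lem:A}, $A\times D(\nu)$ lies in $A'\times D^6\times D(\nu'')$ if $a=1$, and in $A'\times D(\eta_a)\times D(\nu'')$ otherwise. In the second case apply Lemma~\ref{lem:step} with $Z=S^a$. Either way we are reduced to $A'\times D(\R^a\oplus\nu)$. In this way we remove all factors of $A$.

It remains to embed a disc bundle $D(\nu)\to B$ of total dimension $n-3$ with an arbitrary $\Gamma$-structure. Here $B$ is now the union of all the bases. If $b$ is their largest dimension, then $n\ge3b+8$ by \eqref{eq:adm}.

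Embed $B$ in $S^N$ with $N=2b+3$. Choose a handle decomposition of $S^N$ relative to a tubular neighbourhood of $B$. Let $W$ be the union of this neighbourhood and the handles of index at most $2$. Then $W$ is simply connected and has homotopy dimension at most $\max(b,2)$. It is obtained from $S^N$ by successively removing neighbourhoods of cocores, which have codimension at least $3$. By Proposition~\ref{prop:remove}, $W$ is $3$-weighted with convex boundary.

The space $B\Gamma\times B\Spin$ is simply connected. So the $\Gamma$-bundle and the stable Spin bundle $TB\oplus\nu\oplus\xi$ extend over $W$. Call the latter extension $\vartheta$. Put $k=n-3-N\ge b+2$, and choose a bundle $\zeta\to W$ of rank $k+1$ with $\zeta\oplus\xi\cong\vartheta$ stably. Since $TW$ is stably trivial, the simply connected manifold $X=S(\zeta)$ has a $\Gamma$-structure.

Give $X$ a connection metric with small fibres, with the connection constant in the normal direction near $\partial W$, and pull back the weight. This is a $3$-weighted metric with $\II\ge0$. Finally, $S(\zeta)$ has a section over $B$. By construction, the normal bundle of this section is stably isomorphic to $\nu$, compatibly with the Spin structures. As the rank of $\nu$ exceeds $b$, the stable isomorphism comes from an actual one.
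\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geom}]
Let $E\to Q$ now denote a disjoint union of admissible manifolds, with the factors $A$ included in $Q$. Equivariantly under $\Gamma$,
\[
\HP^2=D^8\ \cup\ (S^7\times[0,1])\ \cup\ C .
\]
Here $S^7=S(\HH_{13}\oplus\HH_{23})$, and $C$ is the disc bundle of the Hopf fibration $S^7\to\HP^1=S(\nu_5)$. The middle piece is an $S^3$-bundle over $S^4\times[0,1]$, which we regard as $S(\nu_5\oplus\R)$ minus two polar balls.

The point $x_0=([1:0],\frac12)$ is fixed by $\Gamma$. Its tangent representation is $\nu_5$, and the fibre over it is $S(\xi)$. Hence $E$ contains $\Sigma=S(\xi)|_U$, where $U=D(\nu_5)\to Q$. The Spin structure of $\Sigma$ comes from a unique $\Gamma$-structure on $U$, since $S^3$ is $2$-connected.

Embed $U$ in $X$ by Proposition~\ref{prop:embed}. Let $M_0$ be the boundary of the Spin manifold $D(\xi)\to X$. It is simply connected and also contains $\Sigma$. Put
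\[
M=(E\setminus\operatorname{int}\Sigma)\ \cup\ -(M_0\setminus\operatorname{int}\Sigma).
\]
Gluing the cylinders on $E$ and $M_0$ along $\Sigma$ shows that $[M]=[E]-[M_0]=[E]$. The core of $\Sigma$ has codimension $5$. So $M_0\setminus\Sigma$ is simply connected, and the fundamental group of each component of $E\setminus\operatorname{int}\Sigma$ comes from its boundary. Therefore $M$ is simply connected.

The complement of a ball about $x_0$ in $S(\nu_5\oplus\R)$ is again a linear disc $D(\nu_5)$, and it contains the two poles. Thus $M$ consists of a linear $S^3$-bundle over the complement in $X$ of neighbourhoods of two parallel copies $Q_\pm$ of $Q$, closed up as follows. Along $\partial X$ the disc bundle is attached. Around $Q_\pm$ the bundle is fibrewise the Hopf fibration, and it is filled in with $D^8$ and with $C$ respectively.

By Lemma~\ref{lem:caps}, $D^8$ and $C$ are $\Gamma$-caps whose boundaries are isotopic to Berger spheres with short fibres. Proposition~\ref{prop:insert} and Lemma~\ref{lem:close}, applied with a common small $\eps$, give $\Ric>0$ on $M$.
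\end{proof}

\section{Proof of the Theorem}

\subsection{Reduction to the prime 2}

We use the following results.

\begin{theorem}[Stolz; Kreck--Stolz]\label{thm:stolz}
Let $T:\MSpin\wedge\Sigma^8BPSp(3)_+\to\MSpin$ be the $\MSpin$-module map which assigns to a bundle the total space of the associated $\HP^2$-bundle.
\begin{enumerate}[label=\textup{(\alph*)}]
\item On homotopy groups, the image of $T$ is $\ker\alpha$ \cite{Stolz,KS}.
\item On mod $2$ homology, the image of $T$ is the kernel of $\alpha_*:H_*\MSpin\to H_*ko$ \cite[\S1]{Stolz}.
\end{enumerate}
\end{theorem}

For a partition $J$ of weight $|J|$, let $\pi^J$ be the corresponding product of $KO$-Pontryagin classes. Its Pontryagin character is $p_J$ plus higher terms. Applied to the stable normal bundle, it gives a number $\pi^J(M)\in KO_{\dim M}$, and $\pi^\emptyset=\alpha$.

\begin{theorem}[Anderson--Brown--Peterson \cite{ABP}]\label{thm:abp}
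The numbers $\pi^J$, where $J$ has no part equal to $1$, together with certain Stiefel--Whitney numbers, induce a $2$-local equivalence
\[
\MSpin\ \simeq\ \bigvee_{|J|\text{ even}}ko\langle4|J|\rangle\ \vee\bigvee_{|J|\text{ odd}}ko\langle4|J|-2\rangle\ \vee\ \mathcal H .
\]
Here $\mathcal H$ is a wedge of suspensions of $H\F_2$.
\end{theorem}

\begin{proposition}\label{prop:reduction}
If $I\otimes\Z_{(2)}=\ker\alpha\otimes\Z_{(2)}$, then $I=\ker\alpha$.
\end{proposition}

\begin{proof}
Admissible manifolds are $\HP^2$-bundles, so $I\subset\ker\alpha$. Suppose that equality holds in degrees less than $n$. The subring generated by $A_1$, $A_4$, $A_8$ maps onto $ko_*$. Below degree $n$, the group $\Omega_*$ is therefore the sum of $I$ and this subring. Consequently $\Omega_j\cdot I\subset I$ for $j<n$.

After inverting $2$, the homology of $BPSp(3)$ is that of $BSp(3)$. It is free, lies in even degrees, and is spanned by the images of the products $\HP^i\times\HP^j\times\HP^k$. Hence these products generate $\Omega_*(BPSp(3))[\frac12]$ as a module. The $\HP^2$-bundles over them are admissible, with $b=0$. By Theorem~\ref{thm:stolz}(a), $I_n$ and $(\ker\alpha)_n$ agree after inverting $2$. Together with the hypothesis, this completes the induction.
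\end{proof}

From now on everything is localized at $2$. We first realize the numbers $\pi^J$, and then the summand $\mathcal H$.

\subsection{Pontryagin numbers modulo 2}

We need one kind of complex stage. Let $O(2)$ act on $\C^r\oplus\C$, by conjugation through the determinant on $\C^r$ and in the standard way on $\C$. Write $H^*(BO(2);\F_2)=\F_2[t,c]$ with $t=w_1$ and $c=w_2$. The tautological line $L$ on the associated $\CP^r$-bundle is a real plane bundle with $w(L)=1+t+z$. The relation $z^r(z+c)=0$ gives
\begin{equation}\label{eq:cp}
\int_{\CP^r}z^m=c^{m-r}\quad(m\ge r),\qquad \int_{\CP^r}z^m=0\quad(m<r).
\end{equation}
The $SO(3)$-bundle $L\oplus\det L$ has $w_2=z+t^2$ and $w_3=tz$.

\begin{lemma}\label{lem:base}
For even $e\ge2$, let $B^{4e}$ be the $\CP^{2e-1}$-bundle over $\RP^2$ associated in this way with the tangent bundle. Then $B^{4e}$ is Spin, and $p_1(L\oplus\det L)^e[B^{4e}]$ is odd.
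\end{lemma}

\begin{proof}
Here $c=t^2$ and $t^3=0$, and
\[
w(B^{4e})=(1+t+z)^{2e-1}(1+t+z+c)(1+t)^{-1}(1+t+t^2).
\]
Through degree $2$ this is $(1+c)(1+t^2)=1$. Moreover $p_1\equiv w_2^2=z^2$ modulo $2$, and $z^{2e}=z^{2e-1}c\ne0$.
\end{proof}

For even $k\ge2$ we define an $\HP^2$-tower $\Phi(k)$ of dimension $4k$ with an action of $SO(3)$. Let $SO(3)=Sp(1)/\{\pm1\}$ act on $\HP^{k-2}$ by conjugation. Let $L_0$ be the standard representation of $Sp(1)$, let $L_1$ be the tautological line, and put
\[
\Phi(k)=\mathbb P(L_1\oplus L_0\oplus L_0)\longrightarrow\HP^{k-2}.
\]
The tangent representation at the fixed point is $k$ copies of $\R\oplus\R^3$. Since $k$ is even, $\Phi(k)$ is equivariantly Spin. Let $s_a$ denote the $a$-th power sum in the Pontryagin roots.

\begin{lemma}\label{lem:Phi}
Write $a=e\,a'\ge2$, with $e$ a power of $2$ and $a'$ odd.
\begin{enumerate}[label=\textup{(\alph*)}]
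\item If $a'=1$, then $p_2^{a/2}[\Phi(a)]$ is odd.
\item If $a'\ge3$, then the equivariant integral $\int_{\Phi(a-e)}s_a$ is an odd multiple of $p_1^e$ in $H^*(BSO(3);\Z)/\mathrm{Torsion}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Restrict to $SO(2)$, so that $p_1=y^2$. Let $L_2$ be the tautological line of the last stage. Let $v_1$ and $v_2$ be the Euler classes of the real $4$-plane bundles $L_1\otimes L_0$ and $L_2\otimes L_0$. They satisfy $v_1^{k-1}=0$ and $v_2^2(v_2-v_1)=0$. Stably,
\[
T\Phi(k)=(k-1)\,L_1\otimes L_0+L_2\otimes L_1+2\,L_2\otimes L_0-\operatorname{ad}L_1-\operatorname{ad}L_2 .
\]
Modulo $2$, the three $4$-plane bundles have total Pontryagin class $1+y^2+w^2$, with $w=v_1$, $v_1+v_2$ and $v_2$ respectively. Both adjoint bundles have total Pontryagin class $1+y^2$.

For (a), put $y=0$. Then $p_2\equiv v_2^2$, and $v_2^k=v_1^{k-2}v_2^2$ is the top class.

For (b), let $\sigma_a(w)=r_1^a+r_2^a$, where $r_1+r_2=y^2$ and $r_1r_2=w^2$. Then $s_a\equiv\sigma_a(v_1)+\sigma_a(v_1+v_2)$, and the first term integrates to zero. For even $m\ge2$, the integral of $(v_1+v_2)^m$ over $\HP^2$ is $(m-1)v_1^{m-2}\equiv v_1^{m-2}$. So $\int s_a$ is the coefficient of $w^k$ in $\sigma_a(w)$. Modulo $2$ we have $\sigma_a=\sigma_{a'}^e$, and the leading term of $\sigma_{a'}$ in $w$ is $y^2w^{a'-1}$. The coefficient of $w^{a-e}$ is therefore $y^{2e}$.
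\end{proof}

Let $\mathcal B$ be the graded dual of the Hopf algebra $\F_2[p_1,p_2,\dots]/(p_1)$, with $p_i$ of weight $i$. Up to grading it is $H_*(BSU;\F_2)$, a polynomial algebra with one generator in each weight $a\ge2$ \cite{Adams}. Any element on which a primitive class is nonzero can serve as a generator. The classes $s_a$ are primitive, and so are the classes $p_2^{2^j}$.

As $p_1$ is even on Spin manifolds, the normal Pontryagin numbers of a Spin $4m$-manifold $M$ define an element $\overline M\in\mathcal B_m$. This assignment is multiplicative.

For odd $a\ge3$ put $\Phi_a=\Phi(a-1)$. Define $x_a\in\mathcal B_a$ by taking the coefficient of $p_1$ in the equivariant normal Pontryagin numbers of $\Phi_a$. By Lemma~\ref{lem:Phi}(b), $x_a$ is a polynomial generator.

\begin{proposition}\label{prop:even}
For even $m\ge2$, every element of $\mathcal B_m$ has the form $\overline M$ with $M\in I_{4m}$.
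\end{proposition}

\begin{proof}
Since $I$ is closed under products, it suffices to realize a generator in each even weight $a$, and the products $x_ax_{a'}$ with $a$ and $a'$ odd.

If $a$ is a power of $2$, take $\Phi(a)$. For any other even $a$, let $e$ be as in Lemma~\ref{lem:Phi} and take the $\Phi(a-e)$-bundle over $B^{4e}$. Its number $s_a$ is odd by Lemmas~\ref{lem:base} and~\ref{lem:Phi}. It is admissible, being a tower over $\RP^2$ with $d\ge22$.

For an $SO(3)$-manifold $F$, let $E(F)$ denote the associated bundle over $B^8$. The class
\[
E(\Phi_a\times\Phi_{a'})-\Phi_a\times E(\Phi_{a'})-\Phi_{a'}\times E(\Phi_a)+\Phi_a\times\Phi_{a'}\times B^8
\]
lies in $I$. Equivariant Pontryagin numbers are multiplicative power series in $p_1$. The displayed combination removes the constant terms of the two series. Since $\dim B^8=8$, only the product of their linear terms survives. So the class maps to $p_1^2[B^8]\,x_ax_{a'}=x_ax_{a'}$.
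\end{proof}

\subsection{The \texorpdfstring{$KO$}{KO}-characteristic numbers}

\begin{proposition}\label{prop:KO}
Every element of $\ker\alpha$ has the same numbers $\pi^J$ as some element of $I$, where $J$ ranges over the partitions in Theorem~\ref{thm:abp}.
\end{proposition}

\begin{proof}
Fix $n$ with $KO_n\ne0$. By Theorem~\ref{thm:abp}, the possible values form a finite sum of copies of $KO_n$, indexed by nonempty partitions $J$. By Nakayama's lemma we may work modulo $2$. By triangularity, it is enough to find, for each weight $m$ that occurs, elements of $I_n$ whose numbers vanish for $|J|>m$ and are arbitrary for $|J|=m$.

The classes $\pi^j$ with $j>0$ are additive on $\widetilde{KO}(S^a)$. By Lemma~\ref{lem:A} they are therefore even on $A_a$. So for every product $A$ of the manifolds $A_a$,
\begin{equation}\label{eq:A}
\pi^J(A\times M)\equiv\alpha(A)\,\pi^J(M)\pmod 2 .
\end{equation}

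\emph{Let $m$ be even.} On a $4m$-manifold, $\pi^J$ vanishes for $|J|>m$ and equals $p_J$ for $|J|=m$. The claim follows from Proposition~\ref{prop:even} and \eqref{eq:A}, with $\alpha(A)$ a generator of $KO_{n-4m}$.

\emph{Let $m$ be odd.} Then $\mathcal B_m$ is spanned by elements $x_a\overline M$, where $a$ is odd and $M$ is admissible or a point. Put $F=\Phi_a\times M$, with $SO(3)$ acting on the first factor. Its dimension $4m-4$ is divisible by $8$. So the equivariant index $\chi_J$ of the Dirac operator twisted with $\pi^J(-TF)$ lies in
\[
RO(SO(3))=\Z[\omega],\qquad \omega=\R^3-3,\qquad \operatorname{ch}\omega=2\cosh y-2 .
\]
Let $c_J$ be the coefficient of $\omega$ in $\chi_J$. Comparing characters shows that $c_J=0$ for $|J|>m$, and that $c_J\equiv p_J(x_a\overline M)$ for $|J|=m$.

Let $Y$ be $\CP^1$, $\CP^1\times\CP^1$ or $\HP^2$. Give it the $SO(3)$-bundle $\mathcal O(1)\oplus\R$, $\mathcal O(1,1)\oplus\R$, or the adjoint bundle of the tautological line, respectively. Write $\langle\,\cdot\,\rangle$ for evaluation on the $KO$-fundamental class of $Y$. In each case $\langle\omega\rangle$ generates $KO_{\dim Y}$:
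\begin{itemize}
\item On $S^2$, $\omega$ generates $\widetilde{KO}(S^2)$.
\item On $S^2\times S^2$, the complex index is $y^2[Y]=2$.
\item On $\HP^2$, with $x$ the generator of $H^4$, we have $y^2=4x$ and $p_1=2x$. So the index is $\frac{16}{12}-\frac{8}{24}=1$.
\end{itemize}
All other numbers $\langle\omega^i\pi^{J'}(-TY)\rangle$ with $i\ge1$ vanish, except for the values $16$ and $\pm8$ on $\HP^2$.

Let $E_Y(F)$ be the associated $F$-bundle over $Y$. The class $E_Y(F)-Y\times F$ lies in $I$. The families index theorem \cite{AS} and the Cartan formula for the $\pi^j$ give
\[
\pi^J\bigl(E_Y(F)-Y\times F\bigr)\equiv c_J\langle\omega\rangle\pmod 2 .
\]
This proves the claim for $n=4m-2$, $4m$ and $4m+4$. All remaining $n\ge4m-2$ with $KO_n\ne0$ exceed $4m+4$, and they follow from the last case and \eqref{eq:A}.
\end{proof}

\subsection{The Eilenberg--Mac Lane summand and completion of the proof}

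In this subsection homology has coefficients in $\F_2$. Let $\cA$ be the Steenrod algebra, and let $\cA(1)$ be the subalgebra generated by $Sq^1$ and $Sq^2$. We use three standard facts:
\begin{itemize}
\item $\cA$ is injective among bounded below graded $\cA$-modules \cite{AM}.
\item $[\Sigma^nH\F_2,Y]=\operatorname{Hom}_{\cA}(H^*Y,\Sigma^n\cA)$ for $Y$ bounded below and of finite type \cite{Margolis}.
\item Every map $\Sigma^nH\F_2\to KO$ is null \cite{AH}.
\end{itemize}

Let $\iota=(i,j,r)$ range over the triples of nonnegative integers with $r=0$ or $r\equiv i+j+1\pmod2$. Let $Y_\iota$ be the skeleton of $BO(2)$ of dimension $b_\iota=r+3$. Over it form the tower $Q_\iota$ with stages $\CP^r$, $\HP^i$, $\HP^j$.

The first stage is the one in \eqref{eq:cp}, and is omitted if $r=0$. On the other two stages, the structure group $SO(3)$ of $L\oplus\det L$ acts by conjugation. The homomorphism onto $Sp(1)^2\rtimes SO(3)=\Gamma$ gives a map $Q_\iota\to B\Gamma$. The resulting $\HP^2$-tower has fibre dimension
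\begin{equation}\label{eq:ratio}
d_\iota=2r+4i+4j+8\ \ge\ 2b_\iota+2 .
\end{equation}

The fibre of $Q_\iota$ is simply connected and Spin: it is $2$-connected if $r=0$, and has $w_2=(r+1+i+j)z=0$ otherwise. Let $T_v$ be the vertical tangent bundle, and let $\tau$ be its restriction to the section. Then $\tau-T_v$ is a Spin bundle on $Q_\iota$. The Pontryagin--Thom transfer gives maps of Thom spectra
\[
Y_\iota^{\tau}\longrightarrow Q_\iota^{\tau-T_v}\longrightarrow\MSpin\wedge B\Gamma_+ .
\]
Composing with $T$, we obtain a map $X_\iota:=\Sigma^8Y_\iota^\tau\to\MSpin$. The cells of $X_\iota$ lie in dimensions $d_\iota,\dots,d_\iota+b_\iota$.

\begin{lemma}\label{lem:ideal}
The images of the groups $H_*X_\iota$ generate $\ker(\alpha_*:H_*\MSpin\to H_*ko)$ as an ideal.
\end{lemma}

\begin{proof}
By the Leray--Hirsch theorem, $H^*B\Gamma=\F_2[w_2,w_3,e_1,e_2]$, where $e_i=w_4(\HH_{i3})$. The classes $e_1$ and $e_2$ generate the cohomology of $Sp(3)/Sp(1)^3$. Hence $H_*B\Gamma\to H_*BPSp(3)$ is onto.

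By Theorem~\ref{thm:stolz}(b), it suffices to show that the groups $H_*Y_\iota^\tau$ generate $H_*\MSpin\otimes H_*B\Gamma$ as a module over $H_*\MSpin$. By the graded Nakayama lemma, it is enough that they map onto $H_*B\Gamma$. Dually, we must show that each homogeneous $x\ne0$ in $H^*B\Gamma$ has nonzero fibre integral in some $H^*Y_\iota$.

Write $x=\sum x_{ij}(w_2,w_3)\,e_1^ie_2^j$, and choose $(i,j)$ with $x_{ij}\ne0$. Integration over $\HP^i\times\HP^j$ gives $x_{ij}(z+t^2,tz)$. The monomials $w_2^{e-s}w_3^s$ of a fixed degree have distinct values of $e$. So this polynomial has leading term $t^sz^e$ in $z$, for some $s\le e$.

Choose an allowed $r\in\{e-1,e\}$. By \eqref{eq:cp}, integration over $\CP^r$ gives a polynomial with leading term $t^sc^{e-r}$ in $c$. Its degree is $s+2(e-r)\le r+3$, so it is nonzero on $Y_\iota$.
\end{proof}

\begin{proposition}\label{prop:EM}
Every class in $\Omega_*$ on which all the numbers $\pi^J$ of Theorem~\ref{thm:abp} vanish lies in $I$.
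\end{proposition}

\begin{proof}
Let $R$ be the wedge of all smash products $X=X_{\iota_1}\wedge\dots\wedge X_{\iota_k}$ with $k\ge0$. It is of finite type. Theorem~\ref{thm:abp} provides a section $s:ko\to\MSpin$ of $\alpha$. Multiplication in $\MSpin$ then defines a map
\[
\phi:ko\wedge R\longrightarrow\MSpin .
\]
By Lemma~\ref{lem:ideal} and induction on the degree, $\phi$ is onto in homology. Hence $H^*\mathcal H\to H^*(ko\wedge R)$ is injective.

Consider a summand $\Sigma^nH\F_2$ of $\mathcal H$. The projection $H^*\mathcal H\to\Sigma^n\cA$ extends to $H^*(ko\wedge R)$, and the extension is induced by a map
\[
g:\Sigma^nH\F_2\longrightarrow ko\wedge R .
\]
The composite of $\phi g$ with the projection to $\mathcal H$ is the inclusion of the summand. Its composite with each $\pi^J:\MSpin\to KO$ is null. So the classes $\phi_*g_*(1)$ span the common kernel of the $\pi^J$. It remains to show that the component of $g_*(1)$ in each $\pi_n(ko\wedge X)$ maps into $I$.

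If this component is nonzero, then $g$ induces a nonzero map
\[
H^*(ko\wedge X)=\cA\otimes_{\cA(1)}H^*X\longrightarrow\Sigma^n\cA .
\]
The image of $H^*X$ is a nonzero submodule of a free $\cA(1)$-module, so it meets the socle. That socle lies in degrees at least $n+6$. With $d=\sum d_{\iota_l}$, it follows that $k\ge1$ and
\[
b:=n-d\ \le\ \sum b_{\iota_l}-6 .
\]
By \eqref{eq:ratio}, $d\ge2b+14$.

Apply $s$ to obtain a class in $\pi_n(\MSpin\wedge X)$. Up to an odd multiple, it is represented by a closed $b$-manifold $B$ with a map to $\prod Y_{\iota_l}$ and a Spin structure on $TB\oplus\bigoplus\tau$. Its image in $\Omega_n$ is the fibre product over $B$ of the $k$ pulled-back $\HP^2$-towers. This is a Spin $\HP^2$-tower over $B$ with fibre dimension $d$, and so it is admissible.
\end{proof}

Propositions~\ref{prop:KO} and~\ref{prop:EM} show that $I$ and $\ker\alpha$ agree at the prime $2$. By Proposition~\ref{prop:reduction}, $I=\ker\alpha$ integrally. Theorem~\ref{thm:geom} now gives a simply connected Ricci-positive representative of every nonzero class in $\ker\alpha$, and the zero class is represented by $S^n$. Conversely, $\Ric>0$ implies positive scalar curvature, and hence $\alpha=0$ \cite{Hitchin}. This proves Theorem~\ref{thm:main}. \qed

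\end{document}
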